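\documentclass[journal,12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\title{PCPs of length $O(n\log n)$ from nested expansions over totally split fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct probabilistically checkable proofs of $O(n\log n)$ bits, with a constant number of queries, for the satisfiability of circuits with $n$ gates. In particular, 3SAT has constant-query PCPs whose length is linear in the bit length of the formula. The previous bound, due to Ben-Sasson and Sudan and to Dinur, was $n(\log n)^{O(1)}$. The construction resembles the evaluation of nested expansions on totally split fibres, which Dukes, Micheli and Pallozzi Lavorante used for codes with hierarchical locality, but in place of the line it uses a family of surfaces over a fixed finite field.
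\end{abstract}

\section{Introduction}\label{sec:intro}

The PCP theorem \cite{AS,ALMSS} says that a satisfying assignment of a circuit can be rewritten as a proof that is checked by reading a constant number of bits. How long this proof has to be is a basic question, because its length governs both the cost of verification protocols and the strength of inapproximability results \cite{PS,BS,Dinur,BKKMS,BMVY}. Whether linear length is possible has long been open (see the survey \cite{Gol}).

In this paper we answer the question positively for 3SAT, with length measured against the number of bits of the instance. Measured against the number of gates or clauses, our proofs are longer by a single logarithmic factor.

\subsection{Definitions}

Circuits are Boolean with fan-in two, and inputs count as gates. Distances between words are relative Hamming distances. Averages, inner products and $L^2$ norms on finite sets refer to the uniform probability measure.

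\begin{definition}
A \emph{PCP of length $L(n)$ with $Q$ queries and gap $\varepsilon$} for circuit satisfiability is a randomized polynomial-time verifier which, given a circuit with $n$ gates, reads non-adaptively at most $Q$ bits of a proof of length $L(n)$, and such that
\begin{itemize}
\item if the circuit is satisfiable, some proof is accepted with probability $1$, and
\item otherwise, every proof is rejected with probability at least $\varepsilon$.
\end{itemize}
\end{definition}

A constant number of repetitions turns any constant gap into $1/2$ and leaves the length unchanged.

\subsection{Motivation}

To our knowledge, the shortest PCPs with constant $Q$ and $\varepsilon$ are still those of length $n(\log n)^{O(1)}$ obtained from \cite{BS,Dinur}. Linear length is known if one allows $n^{\epsilon}$ queries and a non-uniform verifier \cite{BKKMS}, or if one allows interaction \cite{BCGRS}.

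Locally testable codes of constant rate and distance exist \cite{DELLM,PK}, but an algebraic PCP asks more of its code. One must multiply codewords, move them along the wires of the circuit, and certify that a codeword vanishes on the message positions. Polynomials allow all three operations. For polynomials, however, constant rate forces the lines on which the degree is tested to be long. We therefore look for a ring of functions that allows the same operations and whose lines have constant size.

\subsection{Our contribution}

\begin{theorem}\label{th:main}
There are absolute constants $Q$ and $\varepsilon>0$ such that circuit satisfiability has a PCP of length $O(n\log n)$ with $Q$ queries and gap $\varepsilon$. The verifier uses $\log_2(n\log n)+O(1)$ random bits, and the proof can be computed in polynomial time from a satisfying assignment.
\end{theorem}

\begin{corollary}\label{cor:main}
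There is an absolute constant $\varepsilon'>0$ such that the following hold.
\begin{enumerate}
\item A 3CNF formula, written as a list of clauses with $N$ bits in total, has a PCP of length $O(N)$ with $O(1)$ queries and gap $1/2$.
\item A deterministic polynomial-time reduction maps 3CNF formulas with $m$ clauses to 3CNF formulas with $O(m\log m)$ clauses. It preserves satisfiability, and if the input is unsatisfiable then every assignment violates at least an $\varepsilon'$ fraction of the output clauses.
\item Under the Exponential Time Hypothesis, Max-3SAT with $M$ clauses cannot be approximated within $1-\varepsilon'/2$ in time $2^{o(M/\log M)}$.
\end{enumerate}
\end{corollary}

We do not obtain length $O(n)$ in the number of gates, and that stronger form of the question remains open. The factor $\log n$ enters only when the circuit is laid out on a Cayley graph. For constraints that already lie on this graph, our proofs have constant rate (Theorem \ref{th:cayley}).

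Our construction resembles the method of Dukes, Micheli and Pallozzi Lavorante \cite{DMP}, which develops that of Tamo and Barg \cite{TB}. They evaluate on totally split fibres of a composition $f\circ h$. These fibres form \emph{nests} on which messages have low degree, and the message space is controlled by the uniqueness of nested $F$-adic expansions. We use a composition $X\to\mathbb A^2\to\mathbb A^2$ of covers of surfaces, with a totally split fibre that carries two transversal families of nests of constant size. We expand functions on $X$ in the coordinates of the middle plane, with $q$-th powers as digits, and expand the digits again. The innermost leading digit turns out to have low degree on all nests at once, however large the cover is.

\emph{Structure of the paper:}
\begin{itemize}
\item Section \ref{sec:test} defines the nests and their codes, and gives a proximity test.
\item Section \ref{sec:pcp} builds the PCP from one algebraic statement, Proposition \ref{prop:tool}, and compares it with earlier constructions.
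\item Section \ref{sec:exist} proves that statement.
\item Section \ref{sec:param} fits the parameters to a given circuit and proves Theorem \ref{th:main} and Corollary \ref{cor:main}.
\end{itemize}

\section{A proximity test for codes on nests}\label{sec:test}

We use the bivariate test of Polishchuk and Spielman \cite{PS}, in the form given in \cite[Section 6]{BS}.

\begin{theorem}[\cite{PS,BS}]\label{th:PS}
There is an absolute constant $c_0\ge1$ with the following property. Let $d\le q/8$. Suppose that $f\colon\F_q^2\to\F_q$ is within $\delta_1$ of a function whose rows have degree at most $d$, and within $\delta_2$ of a function whose columns have degree at most $d$. Then $f$ is within $c_0(\delta_1+\delta_2)$ of a polynomial of degree at most $d$ in each variable.
\end{theorem}

Let $\ell$ be a power of $2$ and put
\[
q=\ell^2,\qquad d_0=8\ell+3,\qquad d=4d_0,\qquad \kappa=4c_0+2,\qquad \lambda=5q^{-1/12}.
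\]
We fix $\ell$ once and for all, so large that $d\le q/8$ and $\lambda\le1/(4\kappa)$. The only growing parameter is an integer $k\ge10$.

\subsection{The nests}

Write $\F_{q^k}=\F_q(\theta)$ and set
\[
G=\SL_2(\F_{q^k}),\qquad
u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
v(s)=\begin{pmatrix}1&0\\\theta s&1\end{pmatrix}.
\]
Let $\Gamma$ be the direct product $\F_q\times\F_q\times G$, and let $x,y\colon\Gamma\to\F_q$ be its first two coordinates. We identify $G$ with the normal subgroup $\{x=y=0\}$. For $s\in\F_q$ let
\[
U(s)=(s,0,u(s^\ell)),\qquad V(s)=(0,s,v(s)).
\]
These elements form subgroups $U$ and $V$ of order $q$.

\begin{definition}
A \emph{nest} is a coset $\omega U$ or $\omega V$ with $\omega\in\Gamma$, and $\cN$ is the set of nests. The code $T_D$ consists of the functions $c\colon\Gamma\to\F_q$ such that $s\mapsto c(\omega U(s))$ and $s\mapsto c(\omega V(s))$ are given by polynomials of degree at most $D$, for every $\omega\in\Gamma$.
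\end{definition}

The codes $T_D$ are invariant under left translation, $T_DT_{D'}\subseteq T_{D+D'}$, and $x,y\in T_1$. Since $G$ is normal and meets $U$ and $V$ trivially, it acts freely from the left on $\cN$, with $2q$ orbits. It acts freely on $\Gamma$ with $q^2$ orbits.

Each $\omega$ lies in exactly two nests. Hence $\Gamma$ is the edge set of a $q$-regular bipartite graph on $\cN$, whose normalized adjacency operator we denote by $A$. Let $P_U$ and $P_V$ be the orthogonal projections of $L^2(\Gamma)$ that average over the nests of each type. We bound the spectrum by the counting method of Sarnak and Xue \cite{SX}.

\begin{proposition}\label{prop:exp}
On functions of mean zero, $\|P_UP_V\|\le\lambda$. Consequently every $f\colon\cN\to\mathbb R$ satisfies
\begin{equation}\label{eq:mix}
\langle f,Af\rangle\le(\E f)^2+\lambda\,\E[f^2].
\end{equation}
\end{proposition}

\begin{IEEEproof}
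Put $m=3k$. We first count the words
\[
u(s_1)v(s_1')\cdots u(s_m)v(s_m'),\qquad s_i,s_i'\in\F_q^*,
\]
that equal $1$ in $G$. Replace $\theta$ by an indeterminate $t$. The word becomes a matrix in $\SL_2(\F_q[t])$ with entries of degree at most $3k$, and it sends $\infty$ to the continued fraction $s_1+1/(ts_1'+1/(s_2+\cdots))$. Expanding at $t=\infty$ recovers $s_1,s_1',s_2,\dots$ in turn, so distinct words give distinct matrices.

Let $p$ be the minimal polynomial of $\theta$. We count the matrices $(m_{ij})$ of this kind that are congruent to $1$ modulo $p$. As $p^2$ divides both $(m_{11}-1)(m_{22}-1)$ and $m_{12}m_{21}=m_{11}m_{22}-1$, we have $m_{11}+m_{22}\equiv2\pmod{p^2}$. This leaves at most $q^{2k+1}q^{k+1}$ diagonals. If $m_{11}m_{22}\ne1$, then $m_{12}$ divides a given nonzero polynomial of degree at most $6k$, so there are at most $2^{6k}q$ choices of $(m_{12},m_{21})$. Otherwise $m_{11}=m_{22}=1$, and there are at most $2q^{2k+1}$ choices. Thus $B=(qP_U-1)(qP_V-1)$ satisfies
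\begin{equation}\label{eq:trace}
\tr(B^m)+|\Gamma|q^m\le|\Gamma|\,2^{6k+1}q^{3k+3}\le2^{6k+1}q^{6k+5}.
\end{equation}

By Jordan's lemma on pairs of projections, $L^2(\Gamma)$ is an orthogonal sum of lines and planes invariant under $P_U$ and $P_V$. On a line, $B$ equals $(q-1)^2$ if both projections are the identity, and has modulus at most $q-1$ otherwise. On a plane, $P_UP_VP_U$ has one nonzero eigenvalue $\tau\in(0,1)$, and $B$ has trace $q^2\tau-2(q-1)$ and determinant $(q-1)^2$. So every eigenvalue of $B$ is positive or has modulus at most $q-1$. Moreover, each eigenvalue $\tau>4/q$ of $P_UP_VP_U$, including $\tau=1$, yields an eigenvalue of $B$ that is at least $q^2\tau/4$.

On functions invariant under left translation by $G$, the operator $P_UP_VP_U$ is the projection onto the constants. Hence the mean-zero eigenvectors for an eigenvalue $\tau>4/q$ form a representation of $G$ without invariant vectors. Since $q$ is even, nontrivial irreducible representations of $G$ have dimension at least $q^k-1$ \cite[\S38]{Dor}. Now \eqref{eq:trace} gives
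\[
(q^2\tau/4)^{3k}\le2^{6k+2}q^{5k+5}.
\]
As $k\ge10$, we get $\tau\le20q^{-1/6}\le\lambda^2$. The same bound is trivial for $\tau\le4/q$, which proves the first claim. The nonzero eigenvalues of $A$ are the numbers $\pm\sqrt\tau$, with the same multiplicities, and \eqref{eq:mix} follows.
\end{IEEEproof}

The usual argument for expander codes \cite{SS} now bounds the distance.

\begin{corollary}\label{cor:dist}
If $D\le q/2$, every nonzero word of $T_D$ has relative weight at least $1/8$.
\end{corollary}

\begin{IEEEproof}
Let $\mu>0$ be the weight, and let $f$ be the indicator of the nests that meet the support. At least half of each such nest lies in the support, so $\E f\le2\mu$. Both nests through a point of the support have $f=1$. Hence $\mu\le\langle f,Af\rangle\le4\mu^2+2\lambda\mu$, and $\lambda\le1/4$.
\end{IEEEproof}

\subsection{Tables and their test}

We do not test $T_d$ directly. The prover will extend each word to a table that is larger by a constant factor.

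\begin{definition}
A \emph{table} is a function $W\colon\Gamma\times\Gamma\to\F_q$ with $W(\gamma\omega,\gamma\omega')=W(\omega,\omega')$ for all $\gamma\in G$. For nests $L,L'$ we call $\{\omega\}\times L'$ a \emph{row}, $L\times\{\omega'\}$ a \emph{column}, and $L\times L'$ a \emph{plane}. Let $\epsilon(W)$ be the fraction of rows plus the fraction of columns on which $W$ has degree greater than $d$. The table is \emph{valid} if $\epsilon(W)=0$.
\end{definition}

A table is stored with one symbol per $G$-orbit, that is, with $q^4|G|$ symbols. If $W$ is valid, then $W(1,\cdot)\in T_d$. The next proof adapts the local correction argument of \cite{DELLM}, and the quotient of a product by a diagonal action appears in \cite{PK}.

\begin{theorem}\label{th:test}
Every table $W$ is within $c_1\epsilon(W)$ of a valid table, where $c_1=288c_0\kappa q^2$.
\end{theorem}

\begin{IEEEproof}
A \emph{system of views} assigns to each plane a function of degree at most $d$ in each variable, in a $G$-invariant way. As $G$ acts freely on planes, views can be chosen independently on representatives of the orbits. Each row or column lies in two planes, and we call it \emph{disputed} if their views differ on it. They then differ on at least half of its points. Let $r$ be the fraction of disputed rows plus the fraction of disputed columns.

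Write $\epsilon=\epsilon(W)$ and start from views closest to $W$. By Theorem \ref{th:PS} their average distance from $W$ is at most $c_0\epsilon$. The fraction of disputed rows is then at most $4c_0\epsilon$, and likewise for columns, so $r\le8c_0\epsilon$. As long as changing the views on one orbit of planes lowers $r$, make such a change. Each step changes $|G|$ planes and lowers the number of disputes by at least $|G|$. There are $|\Gamma||\cN|$ rows and $|\cN|^2$ planes, so the fraction of planes ever changed is at most $8c_0\epsilon|\Gamma|/|\cN|=4c_0q\epsilon$. We claim that at the end
\begin{equation}\label{eq:gap}
r=0\qquad\text{or}\qquad r\ge1/(36\kappa q^2).
\end{equation}

Let $a(L,L')$ be the fraction of disputed rows plus the fraction of disputed columns in $L\times L'$, so that $\E a=r$. Let $A_1$ and $A_2$ denote $A$ acting on the first and on the second argument. For $(\omega,\omega')\in L\times L'$, write $\bar L$ and $\bar L'$ for the other nests through $\omega$ and $\omega'$.

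The planes $\bar L\times L'$ prescribe a polynomial on each row of $L\times L'$, and the planes $L\times\bar L'$ prescribe one on each column. At $(\omega,\omega')$ both prescriptions agree with the view of $\bar L\times\bar L'$, unless $\bar L\times\{\omega'\}$ or $\{\omega\}\times\bar L'$ is disputed. So they differ on a fraction $b\le(A_1a+A_2a)(L,L')$ of the plane. Theorem \ref{th:PS} gives a view within $c_0b$ of the first prescription and within $(c_0+1)b$ of the second. Adopting it would make $a(L,L')\le\kappa b$. Planes in the same orbit share no row or column, so this change can be made on the whole orbit. Since the process has stopped,
\[
a\le\kappa(A_1a+A_2a).
\]
By $G$-invariance, the mean of $a$ over either argument, with the other one fixed, is at most $q^2r$. Applying \eqref{eq:mix} in that argument gives $\langle a,A_ia\rangle\le q^2r^2+\lambda\E[a^2]$. Thus $\E[a^2]\le2\kappa q^2r^2+2\kappa\lambda\E[a^2]$, and
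\begin{equation}\label{eq:a2}
\E[a^2]\le4\kappa q^2r^2.
\end{equation}

Next let $\chi(\omega,L')$ be the indicator of the disputed rows. Suppose the two views on $\{\omega\}\times L'$ differ at $(\omega,\omega')$. Going around the four planes through this point, we see that one of $\{\omega\}\times\bar L'$, $\omega U\times\{\omega'\}$ and $\omega V\times\{\omega'\}$ is also disputed. Hence every disputed row satisfies
\[
\tfrac12\le(A_2\chi)(\omega,L')+a(\omega U,L')+a(\omega V,L').
\]
Multiply by $\chi$, average, and add the corresponding inequality for columns. The terms containing $a$ add up to $2\E[a^2]$. As before, $G$-invariance and \eqref{eq:mix} give $\langle\chi,A_2\chi\rangle\le q^2(\E\chi)^2+\lambda\E\chi$. With \eqref{eq:a2} we obtain
\[
r/2\le q^2r^2+\lambda r+2\E[a^2]\le r/4+9\kappa q^2r^2,
\]
which is \eqref{eq:gap}.

If $c_1\epsilon\ge1$ there is nothing to prove. Otherwise $r\le8c_0\epsilon<1/(36\kappa q^2)$, so $r=0$. The views then glue to a valid table, at distance at most $c_0\epsilon+4c_0q\epsilon\le c_1\epsilon$ from $W$.
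\end{IEEEproof}

\section{Our construction of PCPs using nested expansions}\label{sec:pcp}

\subsection{Main tool for the construction}

The local codes of $T_d$ have rate $O(q^{-1/2})$, so counting constraints says nothing about its dimension. The following proposition, proved in Section \ref{sec:exist}, shows that one can nevertheless interpolate and divide on the subset $G\subseteq\Gamma$.

\begin{proposition}\label{prop:tool}
There is an increasing family of subspaces $\cM_D\subseteq T_D$, for $D\ge0$, which contain the constants, are invariant under left translation by $G$, and satisfy $\cM_D\cM_{D'}\subseteq\cM_{D+D'}$, such that:
\begin{enumerate}
\item some $e\in\cM_{d_0}$, computable in time $|G|^{O(1)}$, has $e(1)=1$ and vanishes on $G\setminus\{1\}$;
\item if $c\in\cM_D$ vanishes on $G$, then $c=xh+yh'$ with $h,h'\in\cM_{D+d_0}$.
\end{enumerate}
\end{proposition}

The word $e$ is used twice. For $w\colon G\to\F_q$ and $c\in T_d$ put
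\[
\widehat w(\omega)=\sum_{\gamma\in G}w(\gamma)\,e(\gamma^{-1}\omega),\qquad
W_c(\omega,\omega')=\sum_{\gamma\in G}e(\gamma\omega)\,c(\gamma\omega').
\]
Then $\widehat w\in\cM_{d_0}$ extends $w$, and $W_c$ is a valid table with $W_c(1,\cdot)=c$.

\subsection{The main construction}

Let $\Sigma=\{u(s),v(s):s\in\F_q\}\subseteq G$. For a function $w$ on $G$ or $\Gamma$ and $\nu\in\Sigma$, write $w_\nu(\omega)=w(\nu\omega)$.

\begin{definition}
An \emph{instance on $G$} is a family of functions $\phi^\nu,\psi^\nu\colon G\to\{0,1\}$ indexed by $\nu\in\Sigma$. A \emph{solution} is a function $w\colon G\to\F_q$ such that, at every point of $G$,
\[
w^3+1=0,\qquad \phi^\nu(w+w_\nu)+\psi^\nu(w^2+ww_\nu+w_\nu^2)=0\quad(\nu\in\Sigma).
\]
\end{definition}

Since $\F_4\subseteq\F_q$, the first equation says that $w$ is a colouring with three colours. The factor $w+w_\nu$ vanishes exactly when two colours are equal, and $w^2+ww_\nu+w_\nu^2$ vanishes exactly when they differ. For $c\colon\Gamma\to\F_q$ define
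\[
\Phi_0[c]=c^3+1,\qquad
\Phi_\nu[c]=\widehat{\phi^\nu}\,(c+c_\nu)+\widehat{\psi^\nu}\,(c^2+cc_\nu+c_\nu^2).
\]
The index set $J=\{0\}\cup\Sigma$ has $2q$ elements.

\begin{construction}\label{con:pcp}
The proof consists of $4q+1$ tables, namely $W$ and $H_j,H_j'$ for $j\in J$. Put $c=W(1,\cdot)$, $h_j=H_j(1,\cdot)$ and $h_j'=H_j'(1,\cdot)$. The verifier picks $\omega\in\F_q^2\times\{1\}$ and $\omega'\in\Gamma$ uniformly, so that the $G$-orbit of $(\omega,\omega')$ is uniform. It accepts if
\begin{itemize}
\item every table has degree at most $d$ on the two rows and the two columns through $(\omega,\omega')$, and
\item $\Phi_j[c]=xh_j+yh_j'$ holds at $\omega'$ for every $j\in J$.
\end{itemize}
\end{construction}

\subsection{Locality and completeness}

The proof has $(4q+1)q^4|G|\log_2q=O(|G|)$ bits, and the verifier reads $O(q^2)$ symbols of it. It computes $\widehat{\phi^\nu}$ and $\widehat{\psi^\nu}$ by itself, in time $|G|^{O(1)}$.

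\begin{lemma}\label{lm:complete}
From a solution $w$ one can compute, in time $|G|^{O(1)}$, a proof that is always accepted.
\end{lemma}

\begin{IEEEproof}
Let $c=\widehat w$. Each $\Phi_j[c]$ lies in $\cM_{3d_0}$ and vanishes on $G$. By Proposition \ref{prop:tool} it equals $xh_j+yh_j'$ for some $h_j,h_j'\in T_d$. The code $T_d$ is given by explicit linear equations, so such a pair can be found by linear algebra. The tables $W_c,W_{h_j},W_{h_j'}$ pass all the checks.
\end{IEEEproof}

\subsection{Soundness}

\begin{lemma}\label{lm:sound}
If the instance has no solution, every proof is rejected with probability at least $1/(64c_1q^2)$.
\end{lemma}

\begin{IEEEproof}
Let $\delta$ be the rejection probability. Every table has $\epsilon(\cdot)\le2\delta$, so by Theorem \ref{th:test} it is within $2c_1\delta$ of a valid table. The set $\{1\}\times\Gamma$ meets a fraction $q^{-2}$ of the $G$-orbits, once each. Hence $c,h_j,h_j'$ are within $2c_1q^2\delta$ of words $\tilde c,\tilde h_j,\tilde h_j'\in T_d$.

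The restriction of $\tilde c$ to $G$ is not a solution, so some $\Phi_j[\tilde c]$ is nonzero at a point of $G$. As $x$ and $y$ vanish on $G$, the word
\[
\Phi_j[\tilde c]-x\tilde h_j-y\tilde h_j'\in T_{3d}
\]
is nonzero. Its weight is at least $1/8$ by Corollary \ref{cor:dist}. The $j$-th identity reads at most four values of $c,h_j,h_j'$, each at a uniformly distributed point. Therefore $\delta\ge1/8-8c_1q^2\delta$ if all four values are charged in full.

To get the stated constant, note that the value of $h_j$ matters only through its disagreement with $\tilde h_j$, and that the proof of Theorem \ref{th:test} gives the distance $5c_0q\epsilon\le c_1\epsilon/2$ whenever $c_1\epsilon<1$. If $\delta<1/(64c_1q^2)$ this applies to every table, and the same computation gives $\delta\ge1/8-4c_1q^2\delta>1/16$, a contradiction.
\end{IEEEproof}

The verifier has $q^4|G|$ random choices. With $\lceil\log_2(q^4|G|)\rceil$ bits it can give each of them at least half of its uniform probability, which at worst halves the gap. We have proved the following.

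\begin{theorem}\label{th:cayley}
The solvability of instances on $G$ has a PCP of length $O(|G|)$, with $O(1)$ queries, constant gap and $\log_2|G|+O(1)$ random bits. The verifier, and the prover given a solution, run in time $|G|^{O(1)}$.
\end{theorem}

\subsection{Comparison with earlier constructions}

The form of the identities in Construction \ref{con:pcp} is not new. Certifying vanishing by division appears in \cite{BS}. Using code automorphisms as wires, over a constant-size field, is the approach of Ben-Sasson, Kaplan, Kopparty and Meir \cite{BKKMS}. Their code is a tensor power of a transitive algebraic geometry code, and the verifier reads whole axis-parallel lines, of length $n^{\epsilon}$. Our nests have constant size. We also need neither the recursion of \cite{BS} nor the gap amplification of \cite{Dinur}, each of which costs a polylogarithmic factor.

Dinur, Liu and Zhang \cite{DLZ} placed Reed--Solomon constraints on cosets of unipotent subgroups and suggested such codes for PCPs, leaving open their rate at low degree. Kopparty and Tamo \cite{KT} used $F$-adic expansions to obtain positive rate at every local rate, with local codes of polynomial length. Good locally testable codes with the multiplication property are constructed in the recent preprint \cite{Mult}, and we do not claim their existence as a contribution. Our verifier needs in addition both parts of Proposition \ref{prop:tool} on a single group orbit, so we prove directly all that we use.

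\subsection{Toy example}

The mechanism behind Proposition \ref{prop:tool} is visible on the curve $z^2+z=x$ over $\F_2$, whose fibre over $x=0$ is totally split. Every $F\in\F_2[z]$ has a unique expansion $F=F_0^2+F_1^2x$. Replace a function $f$ by the leading digit $F_1$ of $F=xf$. For $f=z^5$ we have $xf=z^7+z^6=(z^4+z^3)^2+(z^3)^2x$, so $f$ is replaced by $z^3$. Iterating gives
\[
z^5\longmapsto z^3\longmapsto z^2\longmapsto z\longmapsto z.
\]
The values on the fibre never change, while the degree falls to a level that does not depend on the starting function. We now show that, on suitable surfaces, this level does not depend on the size of the cover either.

\section{Existential results via Lang's theorem}\label{sec:exist}

Digit extraction is the Cartier operator. Its contracting effect on degrees is used in \cite{Chr}, and it is a standard source of sections in characteristic $p$ \cite{Sch}. Lemma \ref{lm:taylor} below is modelled on Fontaine's ramification bound \cite{Fon}. The exponent $\ell$ in $U(s)$ was suggested by the supersingular locus of Hilbert modular surfaces at inert primes \cite{BG}. No result of these four papers is needed.

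\subsection{Background on the Lang cover}

For an $\F_q$-algebra $R$ let $\mathbf G(R)=\SL_2(R\otimes_{\F_q}\F_{q^k})$. This is a connected algebraic group over $\F_q$ with $\mathbf G(\F_q)=G$. In the basis $1,\theta,\dots,\theta^{k-1}$, a matrix $g$ has $4k$ coordinates in $R$. Raising them to the $q$-th power defines a homomorphism $g\mapsto g^{(q)}$. By Lang's theorem \cite{Lang}, the map $g\mapsto g^{-1}g^{(q)}$ is a finite \'etale cover of $\mathbf G$, and $G$ acts simply transitively on its geometric fibres by left multiplication.

We pull this cover back to the plane. Put
\[
a=(x^q-x)^\ell,\qquad b=y^q-y,\qquad M=v(b)u(a),
\]
and let $\cO$ be the coordinate ring of
\[
X=\{(x,y,g)\in\mathbb A^2\times\mathbf G:\ g^{(q)}=gM\}.
\]
Then $\cO$ is finite \'etale, hence projective, over $\F_q[x,y]=\cO^G$. Over $\F_q^2$ we have $M=1$. So the fibre over the origin of the composition
\[
(x,y,g)\longmapsto(x,y)\longmapsto(x^q-x,\,y^q-y)
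\]
is totally split and equals $\Gamma$. In particular $\cO/(x,y)$ is the ring of all functions $G\to\F_q$.

Let $K$ be an algebraic closure of $\F_q(x,y)$. Extend to $K$ the ultrametric absolute value given on polynomials by $|f|=2^{\deg f}$, with $\deg$ the total degree. Let $\Xi$ be the set of $\F_q[x,y]$-algebra homomorphisms $\cO\to K$, so that $\cO\otimes_{\F_q[x,y]}K=K^\Xi$. For $f\in\cO$ define
\[
\deg f=\max_{\xi\in\Xi}\log_2|\xi(f)|.
\]
This extends the total degree and is $G$-invariant. It satisfies $\deg(ff')\le\deg f+\deg f'$ and $\deg(f+f')\le\max(\deg f,\deg f')$.

\begin{lemma}\label{lm:root}
Let $\tau$ be an $\F_q$-algebra homomorphism from $\cO$ to a ring with a multiplicative ultrametric norm. If $\|\tau(x)\|,\|\tau(y)\|\le2$, then $\|\tau(f)\|\le2^{\deg f}$ for all $f\in\cO$.
\end{lemma}

\begin{IEEEproof}
The element $f$ is a root of $\prod_{\gamma\in G}(T-\gamma f)=T^{|G|}+\sum_{i\ge1}p_iT^{|G|-i}$, where $p_i\in\F_q[x,y]$ has degree at most $i\deg f$. Thus $\|\tau(p_i)\|\le2^{i\deg f}$. If $\|\tau(f)\|>2^{\deg f}$, the leading term of the equation for $\tau(f)$ would have larger norm than all the others, which is impossible.
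\end{IEEEproof}

Let $P$ be a power of $q$. The relative Frobenius of an \'etale map is an isomorphism \cite[Tag 0EBS]{Stacks}, so every $F\in\cO$ has a unique expansion
\begin{equation}\label{eq:expansion}
F=\sum_{0\le i,j<P}F_{ij}^P\,x^iy^j,\qquad F_{ij}\in\cO.
\end{equation}
It is obtained by nesting the expansion for $P=q$. We write $\cC(F)=F_{P-1,P-1}$ for the leading digit. By uniqueness, $\cC$ is additive and
\begin{equation}\label{eq:rules}
\cC(f^PF)=f\,\cC(F),\qquad \cC\big((xy)^{P-1}\big)=1.
\end{equation}
Let $\tau\colon\cO\to K[[\alpha,\beta]]$ be a ring homomorphism with constant term $\tau_0$, such that $\tau(x)=\tau_0(x)+\alpha$ and $\tau(y)=\tau_0(y)+\beta$. Applying $\tau$ to \eqref{eq:expansion} and reducing modulo $(\alpha^P,\beta^P)$ shows that
\begin{equation}\label{eq:coeff}
\tau_0(\cC(F))^P\ \text{ is the coefficient of }(\alpha\beta)^{P-1}\text{ in }\tau(F).
\end{equation}

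\subsection{The degree of the leading digit}

\begin{lemma}\label{lm:taylor}
For every $P$ and every $F\in\cO$, we have $\deg\cC(F)\le(\deg F)/P+8\ell$.
\end{lemma}

\begin{IEEEproof}
Put $\rho=2^{-4\ell}$, and on $K[[\alpha,\beta]]$ let $\|\sum c_{ij}\alpha^i\beta^j\|=\sup|c_{ij}|\rho^{i+j}$. The series of finite norm form a ring. The norm is multiplicative on it, being the limit of the Gauss norms of smaller radii. The norm of a matrix is the largest norm of its coordinates. This is ultrametric and submultiplicative, because the structure constants lie in $\F_q$.

Fix $\xi\in\Xi$, and let $g\in\mathbf G(K)$ be the corresponding solution of $g^{(q)}=gM$. We solve the equation of $X$ over $(x+\alpha,y+\beta)$. With $\alpha'=\alpha^q-\alpha$ and $\beta'=\beta^q-\beta$, both of norm $\rho$, it reads
\[
\tilde g^{(q)}=\tilde g\,v(\beta')\,M\,u(\alpha'^{\,\ell}).
\]
Substitute $\tilde g=gZv(-\beta')$. Since $u(a)$ commutes with $u(\alpha'^{\,\ell})$, the equation becomes $Z=\Psi(Z)$, where
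\[
\Psi(Z)=\Big[M\,Z^{(q)}\,v(-\beta'^{\,q})\,M^{-1}\Big]\Big[v(b)\,u(-\alpha'^{\,\ell})\,v(-b)\Big].
\]
Suppose $\|Z-1\|\le\rho$. As $\|M^{\pm1}\|\le2^{q(\ell+1)}$, the first bracket is within $2^{2q(\ell+1)}\rho^q$ of $1$. As $|b|=2^q$, the second is within $2^{2q}\rho^\ell$ of $1$. Both bounds are at most $\rho$, because $4\ell(\ell-1)\ge2q$. Hence $\|\Psi(Z)-1\|\le\rho$.

Moreover $\Psi(1)\equiv1$ modulo $(\alpha,\beta)$, and $\Psi$ turns a congruence modulo $(\alpha,\beta)^j$ into one modulo $(\alpha,\beta)^{qj}$. So the iterates $\Psi^i(1)$ stabilize coefficient by coefficient, to a fixed point $Z\equiv1$ of determinant $1$ with $\|Z-1\|\le\rho$.

The point $(x+\alpha,y+\beta,\tilde g)$ defines a homomorphism $\tau$, with $\tau_0=\xi$, from $\cO$ to the series of finite norm. Lemma \ref{lm:root} gives $\|\tau(F)\|\le2^{\deg F}$. By \eqref{eq:coeff},
\[
|\xi(\cC(F))|^P\le2^{\deg F}\rho^{-2(P-1)}.
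\]
Taking logarithms and the maximum over $\xi$ proves the claim.
\end{IEEEproof}

\begin{remark}
The bound does not involve $k$. The exponent $\ell$ in $a$ makes the second bracket small at radius $2^{-O(\sqrt q)}$, and this is why $d_0$ is far below the size $q$ of a nest.
\end{remark}

\subsection{Interpolation and division}

\begin{IEEEproof}[Proof of Proposition \ref{prop:tool}]
Let $\cM_D$ consist of the restrictions to $\Gamma$ of the functions $f\in\cO$ with $\deg f\le D$. These spaces increase with $D$, contain the constants, are $G$-invariant and multiply as required.

Let $(x_0,y_0,g_0)\in\Gamma$. For an indeterminate $s$, the points $(x_0+s,y_0,g_0u(s^\ell))$ and $(x_0,y_0+s,g_0v(s))$ satisfy the equation of $X$. Each defines a homomorphism $\cO\to\F_q[s]$. Lemma \ref{lm:root}, for the norm $2^{\deg_s}$, shows that $f$ has degree at most $\deg f$ on both nests through the point. So $\cM_D\subseteq T_D$.

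\emph{Part 1.} Let $g_1,\dots,g_{4k}\in\cO$ be the coordinates of $g$, and let $\iota_1,\dots,\iota_{4k}\in\F_q$ be those of the identity. The function
\[
F_0=\prod_{j=1}^{4k}\big(1-(g_j-\iota_j)^{q-1}\big)
\]
restricts on $G$ to the indicator of $1$. At each $\xi\in\Xi$ the equation of $X$ gives $\|g\|^q\le2^{q(\ell+1)}\|g\|$, so $\deg g_j\le q/(\ell-1)\le2\ell$. Thus $\deg F_0\le8k\ell q$. Let $P$ be the least power of $q$ with $P\ge8k\ell q$, and put
\[
e=\cC\big((xy)^{P-1}F_0\big).
\]
Lemma \ref{lm:taylor} gives $\deg e\le3+8\ell=d_0$. Since $F_0-F_0^P\in(x,y)$, we have
\[
(xy)^{P-1}F_0\equiv(xy)^{P-1}F_0^P\pmod{(x^P,y^P)}.
\]
By \eqref{eq:rules}, $e\equiv F_0$ modulo $(x,y)$, so $e$ has the required values on $G$.

To evaluate $e$ at $(x_0,y_0,g_0)\in\Gamma$, work in $\F_q[\alpha,\beta]/(\alpha^P,\beta^P)$. Starting from $g_0$, iterate
\[
\tilde g\longmapsto\tilde g^{(q)}M(x_0+\alpha,y_0+\beta)^{-1}.
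\]
Each step multiplies the order of the error by $q$, so $O(\log P)$ steps give the expansion of $g$ at this point. The value of $e$ lies in $\F_q$ and hence equals its own $P$-th power, so \eqref{eq:coeff} computes it. As $P=O(k)$, this takes time $k^{O(1)}$ per point.

\emph{Part 2.} Since $\cO$ is finitely generated and projective, there are finitely many $b_i\in\cO$ and $\F_q[x,y]$-linear maps $\pi_i\colon\cO\to\F_q[x,y]$ with $F=\sum_i\pi_i(F)b_i$ for all $F\in\cO$. Each $\pi_i$ extends to a $K$-linear form on $K^\Xi$. So there is a constant $C$, which may depend on $k$ but not on $F$, such that $\deg\pi_i(F)\le\deg F+C$ and $\deg b_i\le C$.

Suppose $\deg f\le D$ and $f$ vanishes on $G$. Then $f\in(x,y)$. Take a power $P\ge2C$ of $q$ and set $F=(xy)^{P-1}f^P$. We have $F\in(x^P,y^P)$ and $\deg F\le P(D+2)$. By linearity, each polynomial $\pi_i(F)$ lies in the ideal $(x^P,y^P)$ of $\F_q[x,y]$, so each of its monomials is divisible by $x^P$ or by $y^P$. Sorting the monomials accordingly gives
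\[
F=x^PH+y^PH',\qquad \deg H,\ \deg H'\le\deg F+2C\le P(D+3).
\]
By \eqref{eq:rules}, $f=\cC(F)=x\,\cC(H)+y\,\cC(H')$. By Lemma \ref{lm:taylor}, both $\cC(H)$ and $\cC(H')$ have degree at most $D+3+8\ell=D+d_0$.
\end{IEEEproof}

\section{Choice of parameters for a given circuit}\label{sec:param}

It remains to turn a circuit into an instance on $G$. Let $\Lambda$ be the graph on $G$ with edges $\{\gamma,\nu\gamma\}$ for $\nu\in\Sigma$. For $S\subseteq G$, let $\partial S$ be the set of vertices outside $S$ with a neighbour in $S$.

\begin{lemma}\label{lm:boundary}
If $|S|\le2|G|/3$, then $|\partial S|\ge|S|/8$.
\end{lemma}

\begin{IEEEproof}
After inverting all elements we may use the edges $\{\gamma,\gamma\nu\}$. Regard functions on $G$ as functions on $\Gamma$ through the third coordinate. Then $(P_U+P_V)/2$ is a random walk along these edges. By Proposition \ref{prop:exp} and Jordan's lemma, its norm on mean-zero functions is at most $(1+\lambda)/2\le5/8$. If $S$ has density $\mu$, a step from a uniform vertex therefore goes from $S$ to its complement with probability at least $\frac38\mu(1-\mu)\ge\mu/8$. This probability is at most $|\partial S|/|G|$.
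\end{IEEEproof}

The next lemma is a case of a theorem of Krivelevich and Nenadov (see \cite{Kri}), whose method goes back to \cite{PRS}. We give the proof to show that it is algorithmic. Put $R=\lceil\log|G|/\log(17/16)\rceil$.

\begin{lemma}\label{lm:minor}
Let $Y$ be a graph with $h$ vertices and maximum degree at most $4$, and suppose that $|G|\ge96h(6R+1)$. In deterministic polynomial time one can find disjoint nonempty connected sets $S_i$ in $\Lambda$, one for each vertex $i$ of $Y$, such that $\Lambda$ has an edge between $S_i$ and $S_j$ whenever $ij$ is an edge of $Y$.
\end{lemma}

\begin{IEEEproof}
We maintain such sets, each of size at most $6R+1$, for the vertices $i$ in a subset $I$. Their union $B$ has size at most $|G|/96$. The rest of $G$ is divided into a discarded set $D$ and a free set $C$, with $|\partial D\cap C|\le|D|/16$. Initially $I=D=\emptyset$.

Whenever $|D|\le2|G|/3$, Lemma \ref{lm:boundary} gives $|D|/8\le|B|+|D|/16$, so in fact $|D|\le|G|/6$. Each step below adds at most $|G|/2$ vertices to $D$. Hence $|D|\le|G|/6$ throughout, and $C$ is never empty.

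Pick $i\notin I$. If $i$ has a neighbour $j\in I$ with $\partial S_j\cap C=\emptyset$, move $S_j$ to $D$ and remove $j$ from $I$. Otherwise choose a vertex of $\partial S_j\cap C$ for each neighbour $j\in I$, or one arbitrary vertex of $C$ if there is no such neighbour. Consider the balls around the chosen vertices in the graph induced on $C$.
\begin{itemize}
\item If some ball $S$ has $|S|\le|C|/2$ and $|\partial S\cap C|\le|S|/16$, move $S$ to $D$.
\item If not, the balls grow by a factor $17/16$ until they exceed $|C|/2$, so those of radius $R$ meet pairwise. Connect the chosen vertices inside $C$ by at most three paths of length at most $2R$. Take the resulting set as $S_i$, and add $i$ to $I$.
\end{itemize}
Every step preserves the invariants. It either enlarges $D$, or enlarges $I$ and leaves $D$ unchanged. So after $O(h|G|)$ steps $I$ contains all vertices of $Y$.
\end{IEEEproof}

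\begin{IEEEproof}[Proof of Theorem \ref{th:main}]
The standard reductions \cite{GJS} turn a circuit with $n$ gates, in polynomial time, into a graph $Y$ of maximum degree $4$ with $h=O(n)$ vertices, which is $3$-colourable if and only if the circuit is satisfiable. Take the least $k\ge10$ with $|G|\ge96h(6R+1)$. Raising $k$ by one multiplies $|G|=q^{3k}-q^k$ by at most $2q^3$, so $|G|=O(n\log n)$. The minimal polynomial of $\theta$ is found by exhaustive search.

Apply Lemma \ref{lm:minor}. Set $\phi^\nu(\gamma)=1$ if $\gamma$ and $\nu\gamma$ lie in the same set $S_i$. Set $\psi^\nu(\gamma)=1$ if they lie in sets $S_i$ and $S_j$ with $ij$ an edge of $Y$. All other values are $0$, so $\phi^\nu$ and $\psi^\nu$ have disjoint supports. A solution of this instance is exactly a colouring of $G$ with three colours that is constant on each $S_i$ and induces a proper colouring of $Y$. Theorem \ref{th:cayley} now gives the PCP.
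\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary \ref{cor:main}]
For the first claim, delete repeated clauses. If $m$ clauses remain, they are written as $m$ distinct strings, so $m\log m=O(N)$. The formula is a circuit with $O(m)$ gates, and we repeat its verifier a constant number of times.

For the second claim, the verifier has $O(m\log m)$ random strings, each of which determines a predicate on at most $Q$ bits. Write each predicate as $O(1)$ clauses with its own auxiliary variables. A violated predicate forces a violated clause.

For the third claim, the sparsification lemma \cite{IPZ} shows that the Exponential Time Hypothesis excludes time $2^{o(m)}$ for 3SAT with $m$ clauses. The second claim applies with $M=O(m\log m)$, so that $M/\log M=O(m)$.
\end{IEEEproof}

We have not tried to optimize the constants. They are very large, since the condition on $\lambda$ alone requires $q\ge(20\kappa)^{12}$.

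\begin{thebibliography}{99}
\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.
\bibitem{AS} S. Arora and S. Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{J. ACM} 45, 1998.
\bibitem{BG} E. Bachmat and E. Z. Goren. On the non ordinary locus in Hilbert--Blumenthal surfaces. \emph{Math. Ann.} 313, 1999.
\bibitem{BMVY} M. Bafna, D. Minzer, N. Vyas and Z. Yun. Quasi-linear size PCPs with small soundness from HDX. \emph{STOC}, 2025.
\bibitem{BCGRS} E. Ben-Sasson, A. Chiesa, A. Gabizon, M. Riabzev and N. Spooner. Interactive oracle proofs with constant rate and query complexity. \emph{ICALP}, 2017.
\bibitem{BKKMS} E. Ben-Sasson, Y. Kaplan, S. Kopparty and O. Meir, with an appendix by H. Stichtenoth. Constant rate PCPs for Circuit-SAT with sublinear query complexity. \emph{J. ACM} 63, 2016.
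\bibitem{BS} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{Chr} G. Christol. Ensembles presque p\'eriodiques $k$-reconnaissables. \emph{Theoret. Comput. Sci.} 9, 1979.
\bibitem{Dinur} I. Dinur. The PCP theorem by gap amplification. \emph{J. ACM} 54, 2007.
\bibitem{DELLM} I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes. Locally testable codes with constant rate, distance, and locality. \emph{STOC}, 2022.
\bibitem{DLZ} I. Dinur, S. Liu and R. Y. Zhang. New codes on high dimensional expanders. arXiv:2308.15563.
\bibitem{Dor} L. Dornhoff. \emph{Group Representation Theory, Part A}. Marcel Dekker, 1971.
\bibitem{DMP} A. Dukes, G. Micheli and V. Pallozzi Lavorante. Optimal locally recoverable codes with hierarchy from nested $F$-adic expansions. arXiv:2207.10383.
\bibitem{Fon} J.-M. Fontaine. Il n'y a pas de vari\'et\'e ab\'elienne sur $\mathbb Z$. \emph{Invent. Math.} 81, 1985.
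\bibitem{GJS} M. R. Garey, D. S. Johnson and L. Stockmeyer. Some simplified NP-complete graph problems. \emph{Theoret. Comput. Sci.} 1, 1976.
\bibitem{Gol} O. Goldreich. Short locally testable codes and proofs: a survey in two parts. In \emph{Property Testing}, LNCS 6390, 2010.
\bibitem{Mult} Good multiplicative locally testable codes from coset complexes over matrix algebras. Preprint, arXiv:2612.16305.
\bibitem{IPZ} R. Impagliazzo, R. Paturi and F. Zane. Which problems have strongly exponential complexity? \emph{J. Comput. System Sci.} 63, 2001.
\bibitem{KT} S. Kopparty and I. Tamo. Algebraic expander codes. arXiv:2603.24788.
\bibitem{Kri} M. Krivelevich. Expanders---how to find them, and what to find in them. In \emph{Surveys in Combinatorics}, 2019.
\bibitem{Lang} S. Lang. Algebraic groups over finite fields. \emph{Amer. J. Math.} 78, 1956.
\bibitem{PK} P. Panteleev and G. Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. \emph{STOC}, 2022.
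\bibitem{PRS} S. Plotkin, S. Rao and W. D. Smith. Shallow excluded minors and improved graph decompositions. \emph{SODA}, 1994.
\bibitem{PS} A. Polishchuk and D. A. Spielman. Nearly-linear size holographic proofs. \emph{STOC}, 1994.
\bibitem{SX} P. Sarnak and X. Xue. Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.} 64, 1991.
\bibitem{Sch} K. Schwede. A canonical linear system associated to adjoint divisors in characteristic $p>0$. \emph{J. Reine Angew. Math.} 696, 2014.
\bibitem{SS} M. Sipser and D. A. Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory} 42, 1996.
\bibitem{Stacks} The Stacks Project Authors. \emph{The Stacks Project}.
\bibitem{TB} I. Tamo and A. Barg. A family of optimal locally recoverable codes. \emph{IEEE Trans. Inform. Theory} 60, 2014.
\end{thebibliography}

\end{document}
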